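\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{{\mathbb{T}^2}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{h_{\text{top}}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\Int}{Int}

\swapnumbers
\theoremstyle{plain}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem*{thm1}{Theorem I}
\newtheorem*{thm2}{Theorem II}
\newtheorem*{thm3}{Theorem III}
\theoremstyle{definition}
\newtheorem{remark}[defn]{Remark}

\begin{document}

\title{Non-convex Hamiltonian systems on the 2-torus: \\ vanishing entropy and invariant tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
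Schr\"oder proved that a Tonelli system on the 2-torus $\T$ with zero topological entropy on a supercritical energy level has invariant tori in all directions. We remove the convexity assumption. If an energy level of contact type in $T^*\T$ encloses a Lagrangian graph and has zero entropy, then every direction is realized by an invariant continuum projecting onto $\T$. Except for finitely many rational directions, this continuum is a nested intersection of invariant thickened tori, and every orbit of the given direction lies on such a set. Two examples show that the continua cannot be replaced by genuine tori and that the contact condition cannot be dropped.
\end{abstract}

{\scriptsize\tableofcontents}

\section{Introduction and main results}

Let $H:T^*\T\to\R$ be a smooth Hamiltonian, where $\T=\R^2/\Z^2$, and let
\[ \phi^t:\Sigma\to\Sigma \]
be its flow on a compact, connected, regular energy level. We write $\pi:\Sigma\to\T$ for the projection and $\Delta_t(v)\in\R^2$ for the displacement, between the times $0$ and $t$, of a lift of the curve $s\mapsto\pi\phi^sv$.

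Suppose that $H$ is Tonelli and that the energy exceeds Ma\~n\'e's strict critical value $c_0$. Theorem I of \cite{schroeder} says that if $\h(\phi^t)=0$, then there are invariant Lipschitz graphs in every direction, and each remaining orbit is trapped between two graphs of the same rational direction. The proof minimizes the action and so depends on fibrewise convexity. We keep only the following two properties of such a level.
\begin{itemize}
\item[(H1)] $\Sigma$ is of contact type: the symplectic form restricts on $\Sigma$ to $d\lambda$ for some contact form $\lambda$.
\item[(H2)] The bounded component of $T^*\T-\Sigma$ contains the graph of a closed 1-form.
\end{itemize}
For Tonelli Hamiltonians, (H2) means precisely that the energy exceeds $c_0$, and it implies (H1), cf.\ \cite{cipp}. Both conditions hold for all fibrewise star-shaped hypersurfaces, that is, for all Reeb flows on the unit cotangent bundle of $\T$. We do not assume that $\Sigma$ is a 3-torus.

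Our main result is proved in section \ref{sec tori}. A \emph{generalized invariant torus} is a nested intersection of invariant open sets homeomorphic to $\T\times\R$. A set \emph{spans} $\T$ if it carries the fundamental class of $\T$; in particular it projects onto $\T$. The precise meaning of these terms is given in definition \ref{def tori}.

\begin{thm1}
Let $\Sigma$ satisfy (H1) and (H2), and let $\h(\phi^t)=0$. Then there is a finite union $\Lambda\subset\R^2$ of rational lines through the origin with the following properties.
\begin{itemize}
\item[(i)] For every $e\in S^1$ there is a compact, connected, invariant set $\TT_e\subset\Sigma$ which has direction $e$ and spans $\T$. If $e\notin\Lambda$, then $\TT_e$ is a generalized invariant torus. If $e\notin\Lambda$ has rational slope, then $\TT_e$ contains a closed orbit.
\item[(ii)] There are a continuous invariant map $\rho:\Sigma\to\R^2$ and a constant $C\geq1$ such that the distance from $\Delta_t(v)/t$ to the segment $[C^{-1},C]\cdot\rho(v)$ tends to $0$ as $|t|\to\infty$, uniformly in $v\in\Sigma$.
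\item[(iii)] Every $v\in\Sigma$ with $\rho(v)\notin\Lambda$ lies on a generalized invariant torus which spans $\T$ and has direction $\rho(v)/|\rho(v)|$.
\end{itemize}
\end{thm1}

Before \cite{schroeder}, invariant circles and tori were obtained from vanishing entropy by Angenent \cite{angenent} for twist maps and by Glasmachers and Knieper \cite{gk2} for Riemannian metrics. In the Riemannian case, continuity of the direction is also due to Glasmachers and Knieper \cite{gk1}. All these results use convexity. For Reeb flows on the unit tangent bundle of $\T$, the forcing of entropy by contractible closed curves is studied in \cite{denvir}.

Our starting point is the theorem of Cristofaro-Gardiner and Edtmair \cite{cge} that every Reeb flow on a closed 3-manifold has a Birkhoff section. They point out that this opens Reeb flows to the theory of surface maps of zero entropy. We have no control on the genus of the section or on the isotopy class of the return map, and for this reason we prove the following in section \ref{sec surfaces}.

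Let $M$ be the mapping torus of a diffeomorphism $f$ of a compact surface $S$. Fix closed 1-forms on $M$ representing a basis of $H^1(M,\R)$. Integrating them along the suspended orbit from $x$ to $f^nx$ and dividing by $n$ defines a continuous map $R_n:S\to H_1(M,\R)$.

\begin{thm2}
Let $S$ be a compact, connected, oriented surface with $\chi(S)<0$, and let $\lambda$ be a 1-form on $S$ with $d\lambda>0$ in $\Int S$. Let $f$ be a diffeomorphism of $S$ such that $f^*\lambda-\lambda$ is exact and $\h(f)=0$.
\begin{itemize}
\item[(i)] The $R_n$ converge uniformly to a continuous invariant map $R:S\to H_1(M,\R)$.
\item[(ii)] There are a finite set $E$ and finitely many rational planes in $H_1(M,\R)$ with the following properties. Each element of $E$ is rational or lies in the homology of a boundary torus of $M$. If $R(x)\notin E$, then $x$ lies on a generalized invariant torus $\bigcap N_j\subset\Int M$ of the suspension flow on which $R$ is constant. The image of $H_1(N_j,\R)$ is one of the planes, and it contains $R(x)$.
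\end{itemize}
\end{thm2}

In genus zero, structure theorems of this kind are due to Franks and Handel \cite{fh} and to Le Calvez and Tal \cite{lct}. We use the results of \cite{lct} in annular covers of $S$, and a theorem of Guih\'eneuf, Le Calvez and Passeggi \cite{glp} on the part of $S$ that these covers do not see. Compactified annular covers are a familiar tool in this subject, cf.\ \cite{lecalvez} for Dehn twists and \cite{gm} for homotopical rotation.

One would like to have genuine tori in theorem I, and no contact hypothesis. In section \ref{sec examples} we show that neither is possible.

\begin{thm3}
\begin{itemize}
\item[(i)] There are a smooth fibrewise star-shaped $\Sigma\subset T^*\T$ with $\h(\phi^t)=0$ and an irrational direction $e$ such that no invariant subset of $\Sigma$ homeomorphic to $\T$ has direction $e$.
\item[(ii)] There are a smooth hypersurface $\Sigma$, arbitrarily $C^0$-close to $\{|p|=1\}$ and with $\h(\phi^t)=0$, and an arc in $S^1$ such that no compact invariant set has an irrational direction in this arc.
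\end{itemize}
\end{thm3}

\begin{remark}
By theorem I, a level satisfying (H1) and (H2) has positive entropy if it has a dense orbit, or an orbit for which $\Delta_t/t$ has linearly independent limits as $t\to+\infty$ and $t\to-\infty$. In the Tonelli case, the sets $\TT_e$ with irrational $e$ are the graphs of \cite{schroeder}. The graph property is special to the convex case and is not reproved here. We do not know whether $\TT_e$ can be chosen to be a torus for almost every $e$, and we prove nothing about tori of higher dimension.
\end{remark}

\section{Definitions, quoted results and notation}

A continuum is a compact connected set. An open subset of an annulus is \emph{essential} if it contains a non-contractible loop. Recurrent means positively recurrent. A subspace of a homology group is rational if it is spanned by integer classes.

\begin{defn}\label{def tori}
Let $Z\subset\Sigma$ be non-empty, compact and invariant.
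\begin{itemize}
\item $Z$ has \emph{direction} $e\in S^1$ if $\Delta_t/|\Delta_t|\to e$ uniformly on $Z$ as $t\to\infty$, and $|\Delta_t|\geq ct$ on $Z$ for some $c>0$ and all large $t$.
\item $Z$ \emph{spans} $\T$ if $\pi^*(dx_1\wedge dx_2)$ is not exact on any neighborhood of $Z$.
\item $Z$ is a \emph{generalized invariant torus} if $Z=\bigcap N_j$, where the $N_j$ are invariant open sets homeomorphic to $\T\times\R$, $\overline{N_{j+1}}\subset N_j$, and each inclusion $N_{j+1}\subset N_j$ is a homotopy equivalence. We use this term for flows on any compact 3-manifold.
\end{itemize}
\end{defn}

A generalized invariant torus has the \v Cech cohomology of $\T$. It may have interior points, like the region between two rational graphs in the convex case.

\subsection{Sections and closed orbits}

Under (H1), $\phi^t$ is a time change of the Reeb flow of $\lambda$ or of its inverse. Neither operation affects the hypotheses or the conclusions of theorem I.

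\begin{thm}[Cristofaro-Gardiner, Edtmair \cite{cge}]\label{section thm}
Every Reeb flow on a closed connected 3-manifold has a Birkhoff section. This is a compact immersed surface bounded by closed orbits, whose interior is embedded and transverse to the flow, and which meets every orbit segment of some fixed length.
\end{thm}

We use it in the following standard form. Blow up each boundary orbit to the torus of its normal directions. This gives a compact manifold $M$, a smooth flow on it and a smooth blow-down map $M\to\Sigma$. A closed 1-form on $M$ dual to the section has integral at least $ct-c'$ on all interior orbit segments of length $t$, with $c>0$. By continuity the same holds on $\partial M$. By the Schwartzman--Fried criterion \cite[theorem D]{fried}, the flow on $M$ has a connected global cross section $S$, transverse up to the boundary. So $M$ is the mapping torus of the return map $f$. The form $d\lambda$ is an area form on $\Int S$, and $f^*\lambda-\lambda$ is the differential of the return time. Further closed orbits can be blown up without losing any of these properties.

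\begin{thm}[Biran, Polterovich, Salamon, theorem B in \cite{bps}]\label{bps}
Let $K$ be a smooth Hamiltonian with compact support in $\{|p|<1\}\subset T^*\T$, and let $z\in\Z^2$. If $K\geq|z|$ on the zero section, then $K$ has a 1-periodic orbit in the homotopy class $z$.
\end{thm}

\begin{lemma}\label{closed orbits}
Under (H1) and (H2) there is $C_0>0$ such that every $z\in\Z^2-\{0\}$ is the class of a closed orbit of $\phi^t$ of period at most $C_0|z|$.
\end{lemma}

\begin{proof}
After a fibrewise translation and a scaling, $\Sigma$ encloses the zero section and lies in $\{|p|<1\}$. On a small collar $(-\delta,\delta)\times\Sigma$ the symplectic form is $d(e^s\lambda)$. Let $K_0$ be a monotone function of $s$ on the collar, equal to $1$ on the inner side and to $0$ on the outer side. Its Hamiltonian vector field is a bounded multiple of the Reeb field, with a factor of constant sign. Apply theorem \ref{bps} to $|z|K_0$ and the classes $\pm z$.
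\end{proof}

\subsection{Surface homeomorphisms}

There is a \emph{Birkhoff connection} from $x$ to $y$ if, for all neighborhoods $U$ of $x$ and $V$ of $y$, some positive iterate of $U$ meets $V$. Two points are in the same \emph{Birkhoff class} if they lie on a finite cycle of such connections. A point of the open annulus is \emph{non-escaping} if its $\omega$-limit set is not empty. Its rotation number is the mean angular displacement, taken along returns to compact sets. The next result is stated in \cite{lct} under the weaker assumption that there is no topological horseshoe.

\begin{thm}[Le Calvez, Tal, theorems A, B and proposition D in \cite{lct}]\label{lct}
Let $g$ be a homeomorphism of $S^1\times\R$, isotopic to the identity and with zero entropy on all compact invariant sets. Fix a lift of $g$, and extend $g$ to the sphere obtained by adding the two ends.
\begin{itemize}
\item[(i)] Every non-escaping point has a rotation number, which is shared by the non-escaping points of its $\omega$-limit set. The rotation number is continuous on the set of non-wandering, non-escaping points.
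\item[(ii)] All non-escaping points of a Birkhoff class in the sphere have the same rotation number.
\item[(iii)] If the two ends are in the same Birkhoff class, then all non-escaping points have the same rotation number.
\end{itemize}
\end{thm}

\begin{thm}[Poincar\'e--Birkhoff, in the form of theorem 2.1 in \cite{glp}]\label{pb}
Let $g$ be a homeomorphism of an open, half-open or closed annulus, isotopic to the identity, such that every non-contractible simple loop in the interior meets its image. If two recurrent points have rotation numbers $r_1<r_2$, then every rational number in $(r_1,r_2)$ is the rotation number of a periodic point.
\end{thm}

Let $F$ be a homeomorphism of a compact surface of negative Euler characteristic, isotopic to the identity, and let $\mu$ be a finite invariant measure. Its rotation vector $\Rot(\mu)$ is the real homology class defined by $\langle[\eta],\Rot(\mu)\rangle=\int\varphi_\eta\,d\mu$, where $\varphi_\eta(x)$ is the integral of the closed form $\eta$ along the path of $x$ under the isotopy.

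\begin{thm}[Guih\'eneuf, Le Calvez, Passeggi, theorem A in \cite{glp}]\label{glp}
Let $F$ be a homeomorphism of a closed oriented surface of genus at least $2$, isotopic to the identity. Suppose that $F$ preserves a probability measure of full support whose rotation vector is a real multiple of an integer class. Then the rotation vector of every ergodic probability measure is a limit of rotation vectors of periodic orbits.
\end{thm}

\section{Exact surface maps of zero entropy, proof of theorem II}\label{sec surfaces}

We first find invariant annuli in annular covers of $S$. Then we show that they embed in $S$, and finally that nothing else contributes to the rotation.

\subsection{The annulus}

Let $g$ be a homeomorphism of the closed annulus $\A$, isotopic to the identity, with $\h(g)=0$. Assume that $g$ is a diffeomorphism of $\Int\A$, and that $\Int\A$ carries a 1-form $\lambda$ with $d\lambda>0$ and $g^*\lambda-\lambda$ exact. The total area may be infinite.

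Fix a lift of $g$. We extend $g$ as a product to $S^1\times\R$ and apply theorem \ref{lct} (i). So every $x\in\A$ has a rotation number $\rot(x)$, and $\rot$ is continuous on the non-wandering set. Let $a$ and $b$ be its values on the lower and upper boundary circle.

\begin{lemma}\label{flux}
Let $Y\subset\Int\A$ be an open set which contains a neighborhood of one end and misses a neighborhood of the other. If $gY\subset Y$ or $g^{-1}Y\subset Y$, then $\overline Y$ is invariant.
\end{lemma}

\begin{proof}
Let $gY\subset Y$, and let $V$ be a smoothly bounded collar of the first end with $V\subset Y$. By exactness and Stokes' theorem, $Y-V$ and $Y-gV$ have the same finite area. This is also the area of $g(Y-V)=gY-gV$. Hence $gY$ is dense in $Y$.
\end{proof}

In particular every non-contractible simple loop in $\Int\A$ meets its image. So theorem \ref{pb} applies to $\A$ and to its essential invariant subannuli.

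\begin{prop}\label{annulus}
Let $J$ be a non-degenerate compact interval containing neither $a$ nor $b$.
\begin{itemize}
\item[(i)] The set $\{\rot\notin\{a,b\}\}$ is open, $\rot$ is continuous on it, and $\rot^{-1}(J)$ is a compact subset of $\Int\A$.
\item[(ii)] Every component of $\rot^{-1}(\Int J)$ is an invariant essential open annulus.
\item[(iii)] Let $z$ be recurrent. If $J$ lies between $\rot(z)$ and the rotation number of a boundary circle, then $\rot^{-1}(J)$ separates $z$ from this circle.
\end{itemize}
\end{prop}

\begin{proof}
Let $U$ be the union of all invariant open sets with compact closure in $\Int\A$. By Poincar\'e recurrence, $\overline U$ consists of non-wandering points, so $\rot$ is continuous on $\overline U$.

\underline{Step 1} (there is a finite set $B\ni a,b$ with $\rot(\A-U)\subset B$). Points escaping from $\Int\A$ have rotation number $a$ or $b$. If there are Birkhoff connections between the ends in both directions, then $\rot$ takes at most three values by theorem \ref{lct} (iii).

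Otherwise, let $V^\pm$ be small collars of the ends. The forward orbit of one of them misses the other. By lemma \ref{flux} the closure of this orbit is invariant, so the full orbits of $V^+$ and $V^-$ are disjoint. Using the lemma again, the forward and the backward orbit of $V^\pm$ have the same closure $X(V^\pm)$ in the sphere, and it is an invariant continuum. Let $X^\pm$ be the intersection of the $X(V^\pm)$ as $V^\pm$ shrinks. Every point of the continuum $X^\pm$ has Birkhoff connections to and from the corresponding end. By theorem \ref{lct} (ii), $\rot$ takes finitely many values on $X^\pm\cap\Int\A$. All other interior points lie outside some $X(V^+)\cup X(V^-)$, and hence in $U$.

In steps 2 and 3 we prove the proposition with $B$ in place of $\{a,b\}$. Part (i) then follows from step 1 and the continuity of $\rot$ on $\overline U$.

\underline{Step 2} (proof of (ii)). Let $O$ be a component of an invariant open set, and suppose that the orbit of $O$ is relatively compact in $\Int\A$. Then $O$ is periodic, because this orbit has finite area. We observe:
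\begin{equation}\label{disc}
\text{if $O$ is not essential, then $\rot$ is constant on $\overline O$.}
\end{equation}
Indeed, $O$ then lifts homeomorphically to the universal cover, and a lift of some $g^q$ preserves the lifted set. So all recurrent points of $O$ have the same rotation number, and they are dense in $O$.

Now let $O$ be a component of $\rot^{-1}(\Int J)$. We have $\rot(\partial O)\subset\partial J$, so $O$ is essential by \eqref{disc}. Disjoint connected essential open sets are linearly ordered, and $g$ preserves the order. Hence the periodic set $O$ is invariant.

Let $D$ be a closed disc with $\partial D\subset O$. Its iterates stay in a compact part of $\Int\A$, so $D\subset U$. Suppose $\max_D\rot>t>\max_{\partial D}\rot$ for some $t$. Then a component of $U\cap\{\rot>t\}$ lies in $D$, contradicting \eqref{disc}. The same applies to the minimum. Thus $D\subset O$, and $O$ is an annulus.

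\underline{Step 3} (proof of (iii)). Take a non-degenerate compact interval $J_0\subset\Int J$. By theorem \ref{pb} the compact set $\rot^{-1}(J_0)$ is not empty. It meets finitely many components of $\rot^{-1}(\Int J)$; let $O$ be the one nearest to the given circle. The component $Y$ of $\A-\overline O$ containing this circle is an invariant half-open annulus, and it misses $\rot^{-1}(J_0)$. Theorem \ref{pb}, applied in $Y$, shows $z\notin Y$.

\underline{Step 4} (we may take $B=\{a,b\}$). Every $\omega$-limit set in $\A$ contains a recurrent point, with the same rotation number. In the first case of step 1, theorem \ref{pb} therefore shows that $\rot$ is constant. In the second case, suppose that $\rot$ takes a value $s\notin\{a,b\}$ on $X^+$. Then it does so at a recurrent point $z\in X^+$. Choose $J$ between $s$ and $b$ and disjoint from $B$. The set $\rot^{-1}(J)$ misses $X^+$, provided we have included the finitely many values $\rot(X^\pm\cap\Int\A)$ in $B$. But $X^+$ joins $z$ to the upper end, contradicting step 3. The case of $X^-$ is the same.
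\end{proof}

\subsection{Annular covers}

Let $S,\lambda,f$ be as in theorem II, and give $S$ a hyperbolic metric with geodesic boundary. The universal cover $\tilde S$ together with its limit set is a closed disc, and lifts of homeomorphisms of $S$ extend to this disc.

Since $\h(f)=0$, the Nielsen--Thurston decomposition of $f$ has no pseudo-Anosov piece \cite{flp}. So some power $F=f^N$ preserves each boundary component and is isotopic to a product of non-zero powers of Dehn twists along disjoint simple closed geodesics in $\Int S$. We call these the \emph{twist curves}; there may be none. The isotopy is allowed to rotate the boundary.

A \emph{region} is a component $P$ of the complement in $\tilde S$ of the lifted twist curves. There is a unique lift $F_P$ of $F$ commuting with the stabilizer of $P$, and it fixes the limit set of $P$ pointwise. Follow the suspended orbit from $x$ to $Fx$, and return along the projection of a path from $F_P\tilde x$ to $\tilde x$. We write $Nv_P\in H_1(M,\R)$ for the class of this loop. The vectors $v_P$ are rational, and there are finitely many of them. For a deck transformation $T$ we have
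\begin{equation}\label{class}
nN\,R_{nN}(x)=nNv_P+[T]+O(1)\qquad\text{if}\quad d(F_P^n\tilde x,T\tilde x)=O(1).
\end{equation}

Let $\gamma$ be a primitive closed geodesic, not necessarily simple, which does not cross a twist curve. Twist curves and boundary components are allowed. Choose an orientation and a lift $\tilde\gamma$, with deck transformation $T$, and a region $P$ with $\tilde\gamma\subset\overline P$. Remove the endpoints of $\tilde\gamma$ from the closed disc and divide by $T$. The result is a closed annulus $\A_\gamma$ whose interior covers $\Int S$, and $F_P$ induces a homeomorphism $g_\gamma$ of $\A_\gamma$.

The map $g_\gamma$ has zero entropy. Indeed, an ergodic measure either lives on a boundary circle or is a countable-to-one extension of an $F$-invariant measure, and such extensions preserve entropy. So proposition \ref{annulus} applies. For the lift $F_P$, a boundary circle has rotation number $0$ if $P$ meets the corresponding side of $\tilde\gamma$, since it then contains limit points of $P$. Consequently:
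\begin{itemize}
\item one of the boundary rotation numbers $a_\gamma,b_\gamma$ is always $0$;
\item for a twist curve the other one is a non-zero integer;
\item both vanish unless $\gamma$ is a twist curve or a boundary component.
\end{itemize}
If the $g_\gamma$-orbit of a point stays at bounded distance from the closed geodesic in $\A_\gamma$, then by \eqref{class} its projection $x\in S$ satisfies
\begin{equation}\label{R formula}
\lim R_n(x)=v_P+\rot\cdot[\gamma]/N .
\end{equation}

\begin{defn}
Set $G_\gamma=\{\rot\notin\{a_\gamma,b_\gamma\}\}\subset\Int\A_\gamma$. We call $\gamma$ \emph{active} if $G_\gamma\neq\emptyset$.
\end{defn}

By theorem \ref{pb}, $\gamma$ is active whenever $a_\gamma\neq b_\gamma$.

\begin{lemma}\label{embedding}
The projection $\bigsqcup_\gamma G_\gamma\to S$ is injective. Only finitely many $\gamma$ are active.
\end{lemma}

\begin{proof}
If the projection is not injective, some $\tilde x\in\tilde S$ projects into $G_\gamma$ and into $G_{\gamma'}$ for two different axes $\tilde\gamma,\tilde\gamma'$. Here $\gamma=\gamma'$ is possible. Choose $P$ with $\tilde\gamma\subset\overline P$; if $\gamma$ is a twist curve, take $P$ on the side of $\tilde\gamma'$. The rotation number of $\tilde x$ along $\tilde\gamma$ is not $0$. By proposition \ref{annulus} (i), $F_P^n\tilde x$ stays near $\tilde\gamma$, and so it converges to an endpoint $\xi$ of $\tilde\gamma$.

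The orbit in $\A_{\gamma'}$ is also relatively compact in the interior. Hence $F_P^n\tilde x$ stays at bounded distance from the geodesic $\tilde\gamma'_n$ whose endpoints are the images under $F_P^n$ of the endpoints of $\tilde\gamma'$. If $\tilde\gamma'\subset\overline P$, then $\tilde\gamma'_n=\tilde\gamma'$, and $\xi$ is an endpoint of $\tilde\gamma'$. Otherwise $\tilde\gamma'$ lies behind a lifted twist curve $\tilde\gamma''\neq\tilde\gamma$ bounding $P$. As $F_P$ fixes the endpoints of $\tilde\gamma''$, all $\tilde\gamma'_n$ lie behind $\tilde\gamma''$. Since $\xi$ is a limit point of $P$, it must be an endpoint of $\tilde\gamma''$. Both cases are impossible, because different axes have no common endpoint.

If $\gamma$ is active, then $G_\gamma$ contains a non-contractible simple loop by proposition \ref{annulus} (ii). By injectivity, these loops project to disjoint simple loops in $S$. They are non-contractible and pairwise non-homotopic, so their number is finite.
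\end{proof}

From now on we regard the $G_\gamma$ as disjoint open subsets of $\Int S$, and we write $G$ for their union. Let $E\subset H_1(M,\R)$ be the finite set consisting of the $v_P$ and of the values of the right side of \eqref{R formula} for $\rot=a_\gamma,b_\gamma$. An element of $E$ is rational unless it comes from a boundary component $\gamma$, and then it lies in the homology of the corresponding boundary torus.

\subsection{The complement of the annuli}

Let $\delta:G\to(0,\infty)$ be the distance from $\rot$ to $\{a_\gamma,b_\gamma\}$ on $G_\gamma$. Fix $\e>0$ such that $3\e<|a_\gamma-b_\gamma|$ whenever $a_\gamma\neq b_\gamma$.

By proposition \ref{annulus}, the compact set $\{\delta\geq\e\}$ meets finitely many components $A_1,\dots,A_m$ of $\{\delta>\e/2\}$, and these are $F$-invariant open annuli. By theorem \ref{pb}, every twist curve is isotopic to the core of some $A_j$. For $\e'$ slightly larger than $\e/2$, the set $A_j\cap\{\delta\geq\e\}$ lies in a single component $A_j'$ of $\{\delta>\e'\}$. Let $A_j^\pm$ be the two components of $A_j-\overline{A_j'}$ adjacent to the ends of $A_j$. They are $F$-invariant open annuli, and
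\[ L_j=A_j-(A_j^+\cup A_j^-) \]
is compact. We call the components $W$ of $S-\bigcup L_j$ the \emph{$\e$-pieces}. They are $F$-invariant, they miss $\{\delta\geq\e\}$, and they correspond to the components of $S$ cut along the cores of the $A_j$.

\begin{prop}\label{pieces}
There is a constant $C_1$, independent of $\e$, with the following property. For every $\e$-piece $W$ there is $v\in E$ such that
\[ \Big|\int R_N\,d\nu-v\Big|\leq C_1\e \]
for all $F$-invariant probability measures $\nu$ with compact support in $W$.
\end{prop}

\begin{proof}
Let $C_1$ be the largest norm of $[\gamma]/N\in H_1(M,\R)$, where $\gamma$ is active or a boundary component. We may assume that $\nu$ is ergodic.

Suppose first that $W$ is an annulus, possibly containing a component of $\partial S$, and let $\gamma$ be the geodesic homotopic to its core. Then $W$ lifts to an invariant annulus in $\A_\gamma$ which has finite area and lies at bounded distance from the closed geodesic. Its points are non-wandering, so $\rot$ is continuous on it. It misses $\{\delta\geq\e\}$, so $\rot$ stays within $\e$ of one of the numbers $a_\gamma,b_\gamma$. The claim follows from \eqref{R formula}.

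Now let $\chi(W)<0$. We embed $F|_W$ in a homeomorphism of a closed surface all of whose periodic orbits rotate slowly, and apply theorem \ref{glp}.

\underline{Step 1} (compactification). At each end of $W$, which is the inner end of some $A_j^\pm$, we add the circle of prime ends. This gives a compact surface $\hat W$, and $F$ extends to a homeomorphism of $\hat W$, cf.\ \cite{mather}.

Let $\tilde W\subset\tilde S$ be a component of the preimage of $W$, with stabilizer $\Gamma$. We have cut along curves isotopic to all twist curves, so $\Gamma$ stabilizes a region $P$. The component $F_P\tilde W$ has the same non-abelian stabilizer $\Gamma$, so it equals $\tilde W$. Thus $F|_{\hat W}$ has a lift commuting with all deck transformations. Hence it is isotopic to the identity, and the lifted isotopy ends at $F_P$. By \eqref{class},
\begin{equation}\label{Rot formula}
\int R_N\,d\nu=v_P+\iota\Rot(\nu)/N,
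\end{equation}
where $\iota:H_1(\hat W,\R)\cong H_1(W,\R)\to H_1(M,\R)$ is induced by inclusion. All rotation numbers below refer to $F_P$.

\underline{Step 2} (slow rotation). Let $T\in\Gamma$ be primitive, with closed geodesic $\gamma$. We claim that every recurrent point $z$ in the image of $\tilde W$ in $\A_\gamma$ satisfies
\begin{equation}\label{slow}
|\rot(z)|\leq\e .
\end{equation}
The image of $\tilde W$ is connected and misses $\{\delta\geq\e\}$. Since $\Gamma$ is not cyclic, this image accumulates at limit points of $P$, hence on a boundary circle of rotation number $0$. If \eqref{slow} failed, there would be an interval $J\subset\pm(\e,2\e)$ between $0$ and $\rot(z)$. We have $\delta\geq\e$ on $\rot^{-1}(J)$, which contradicts proposition \ref{annulus} (iii).

This has three consequences.
\begin{itemize}
\item A periodic orbit in $W$ has rotation vector $0$, or $t[\gamma]$ with $0<|t|\leq\e$. In the second case $t\notin\{a_\gamma,b_\gamma\}$, so $\gamma$ is active.
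\item Every component of $\partial S$ in $W$ has rotation number $0$, by the choice of $\e$.
\item Every circle of prime ends has rotation number in $[-\e,\e]$. Otherwise theorem \ref{pb}, applied to the union of $A_j^\pm$ and this circle, gives a periodic point in $A_j^\pm$ violating \eqref{slow}.
\end{itemize}

\underline{Step 3} (collars). On a component of $\partial S$ in $W$, the map $F$ is a circle diffeomorphism whose lift $h$ has a fixed point $x_0$. Let $X_t$ be the vector field generating the isotopy $(1-t)\,\mathrm{id}+th$, so that $X_t(x_0)=0$. Attach a collar $S^1\times[0,1]$ along $S^1\times\{0\}$. On $\{y\leq1/2\}$ we extend $F$ by the time-one map of the Hamiltonian $\kappa(y)X_t(x)$, where $\kappa(y)=y$ near $0$ and $\kappa=0$ near $1/2$. On $\{y\geq1/2\}$ we set $F(x,y)=(x+\e(y-1/2),y)$.

This extension preserves the area $dx\,dy$ and the segment $\{x_0\}\times[0,1/2]$. So all rotation numbers in the collar lie in $[0,\e]$, and their mean is positive. Let $W^*$ be $\hat W$ with these collars attached. The extended map is still isotopic to the identity.

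\underline{Step 4} (a measure with rational rotation vector). Let $\eta$ be a closed 1-form with compact support in $\Int\hat W$. The function $\varphi_\eta$ satisfies $d\varphi_\eta=F^*\eta-\eta$ and vanishes on $\partial\hat W$, so it also has compact support in $\Int\hat W$. By exactness,
\[ \int_W\varphi_\eta\,d\lambda=-\int_W(F^*\eta-\eta)\wedge\lambda=\int_WF^*\eta\wedge(F^*\lambda-\lambda)=0 . \]
Hence the rotation vector of the area of $W$ is a real linear combination of the boundary classes of $W^*$.

Each boundary circle of $W^*$ is adjacent to an invariant annulus whose area has non-zero mean rotation number. This annulus is either a collar from step 3 or some $A_j^\pm$, on which $\rot$ does not vanish. Adding suitable positive multiples of these areas makes all coefficients rational. We obtain a finite invariant measure of full support on $W^*$ with rational rotation vector.

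\underline{Step 5} (doubling). Double the surface $W^*$, the map, the isotopy and the measure. The double is closed and has genus at least $2$. After normalizing the measure, theorem \ref{glp} applies. Folding the double back onto $W^*$, we see that $\Rot(\nu)$ is a limit of rotation vectors of periodic orbits in $W^*$. By steps 2 and 3, $|\iota\Rot(\nu)|\leq NC_1\e$. The claim follows from \eqref{Rot formula}, with $v=v_P$.
\end{proof}

\subsection{The proof of theorem II}

\begin{proof}
(i) We claim that for all $x\in S$ and $\eta>0$ there are a compact $F$-invariant neighborhood $Q$ of $x$ and a vector $v$ such that $|\int R_N\,d\nu-v|\leq\eta$ for all invariant probability measures $\nu$ on $Q$.

For $x\in G$, take the closure of an annulus from proposition \ref{annulus} (ii), with $J$ short, and use \eqref{R formula}. For $x\notin G$, let $Q$ be the closure of the $\e/2$-piece containing $x$. This piece misses the open set $\{\delta>\e/2\}\supset\bigcup L_j$, so $Q$ lies in an $\e$-piece. For small $\e$, proposition \ref{pieces} gives the claim, with $v\in E$.

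The $R_{nN}$ are the Birkhoff averages of $R_N$ under $F$. Hence $|R_n-v|\leq2\eta$ on $Q$ for all large $n$. By compactness of $S$, the $R_n$ converge uniformly. The limit $R$ is continuous and $f$-invariant, and $R(S-G)\subset E$.

(ii) Let $R(x)\notin E$. Then $x$ lies in some $G_\gamma$, and \eqref{R formula} shows that $[\gamma]\neq0$ in $H_1(M,\R)$. For $\eta$ smaller than the distance from $R(x)$ to $E$, let $O_\eta$ be the component of $x$ in $\{|R-R(x)|<\eta\}$. It lies in $G$, hence in $G_\gamma$. By \eqref{R formula} it is one of the $F$-invariant annuli of proposition \ref{annulus} (ii).

The $f$-iterates of $O_\eta$ are equal or disjoint. Let $f^k$ be the first one to return. It preserves the ends of $O_\eta$, since otherwise $[\gamma]=-[\gamma]$ in $H_1(M,\R)$. So the suspension $N_\eta$ of $O_\eta$ is homeomorphic to $\T\times\R$. For $\eta'<\eta$, the annulus $O_{\eta'}$ is essential and relatively compact in $O_\eta$. It is periodic under $f^k$, which preserves the order of disjoint essential subannuli, so it is $f^k$-invariant. Hence $N_{\eta'}\subset N_\eta$ is a homotopy equivalence.

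Therefore $\bigcap_\eta N_\eta$ is a generalized invariant torus on which $R$ is constant. The image of $H_1(N_\eta,\R)$ contains $[\gamma]$ and $R(x)$. These are independent, as the class of the fibration $M\to S^1$ takes the values $0$ and $1$ on them. So the image is the rational plane spanned by $[\gamma]$ and $v_P$. By lemma \ref{embedding} there are finitely many such planes.
\end{proof}

\section{Invariant tori in all directions, proof of theorem I}\label{sec tori}

\begin{proof}
Take $M,S,f$ as after theorem \ref{section thm}. By lemma \ref{closed orbits} there are infinitely many closed orbits, and after blowing up some of them we have $\chi(S)<0$. Invariant measures of $f$ in $\Int S$ have zero entropy by Abramov's formula, and those on $\partial S$ have zero entropy as well. So $\h(f)=0$ and theorem II applies. We write $\pi_*:H_1(M,\R)\to\R^2$ for the map induced by $M\to\Sigma\to\T$.

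\underline{Step 1} (proof of (ii)). Extend $R$ to a continuous flow-invariant map on $M$. On $\partial M$ it takes values in the finite set $E$, so it is constant on each boundary torus. Hence $\pi_*R$ descends to a continuous invariant map $\rho:\Sigma\to\R^2$. If an orbit segment of length $t>0$ in $M$ crosses $S$ exactly $n$ times, then $\Delta_t=n\rho+o(t)$, uniformly in the segment. The return time is bounded and bounded away from $0$, which gives (ii) for $t\to+\infty$. For negative times use $\Delta_{-t}(v)=-\Delta_t(\phi^{-t}v)$.

In particular, a compact invariant set on which $\rho$ is a constant $w\neq0$ has direction $w/|w|$.

\underline{Step 2} (proof of (iii)). The homology of a boundary torus is mapped by $\pi_*$ to the multiples of the class of a closed orbit. So $\pi_*E$ lies in finitely many rational lines. Let $\Lambda$ be the union of these lines and of the images of those planes from theorem II on which $\pi_*$ is not injective.

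Let $\rho(v)\notin\Lambda$. By theorem II (ii), $v$ lies on a generalized invariant torus $Z=\bigcap N_j\subset\Int M\subset\Sigma$ on which $\rho$ is constant. By the choice of $\Lambda$, the map $\pi_*:H_1(N_j,\R)\to\R^2$ is an isomorphism. Hence $\pi^*(dx_1\wedge dx_2)$ is not exact on $N_j\cong\T\times\R$. Every neighborhood of $Z$ contains some $N_j$, so $Z$ spans $\T$.

\underline{Step 3} (proof of (i)). On the closed orbit of class $z$ from lemma \ref{closed orbits}, $\rho$ is a positive multiple of $z$ and $|\rho|\geq c:=1/(CC_0)$. Rational directions are dense and $\rho(\Sigma)$ is compact. So for every $e\in S^1$ there is $v_e\in\Sigma$ with $\rho(v_e)\in[c,\infty)\cdot e$. For rational $e$ we take $v_e$ on a closed orbit.

For $e\notin\Lambda$, let $\TT_e$ be the generalized torus through $v_e$ given by step 2. For $e\in\Lambda$, choose $e_j\to e$ with $e_j\notin\Lambda$ such that the $\TT_{e_j}$ converge in the Hausdorff metric, and let $\TT_e$ be the limit. It is compact, connected and invariant, and $\rho$ is constant on it with value in $[c,\infty)\cdot e$. Every neighborhood of $\TT_e$ is a neighborhood of some $\TT_{e_j}$, so $\TT_e$ spans $\T$.
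\end{proof}

\section{Two examples, proof of theorem III}\label{sec examples}

The first example uses the conjugation method of Anosov and Katok \cite{ak}, in the spirit of the invariant pseudo-circles of Handel \cite{handel} and Herman \cite{herman}. The second one is a Hamiltonian version of Wilson's plug \cite{wilson}, cf.\ also \cite{ginzburg}.

\begin{proof}[Proof of theorem III (i)]
All functions below are smooth for $p\neq0$ and positively homogeneous of degree one in $p$. For a short closed arc $I\subset S^1$ centered at $e_1=(1,0)$, let $C(I)=\{(x,p):p/|p|\in I\}$. There are convex functions $G(p)\geq0$ vanishing exactly on $C(I)$. One can take
\[ G(p)=\int_{S^1}\max(0,\langle p,w\rangle)\,m(w)\,dw, \]
where $m\geq0$ is smooth and its support is the arc polar to $I$. If $m$ is $L^1$-close to the indicator function of $\{w_1<0\}$, then $G$ is close to $|p|-p_1$.

We construct arcs $I_1\supset I_2\supset\dots$ shrinking to $e_1$, and functions
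\[ Q_n(p)=\langle a_n,p\rangle+G_n(p)>|p|/2, \]
where $a_n$ has rational slope and $G_n\geq0$ is convex and vanishes exactly on $C(I_n)$. We also construct homogeneous symplectomorphisms $\psi_n$, supported in $C(I_n)$ and preserving $Q_n$. We write
\[ \Psi_n=\psi_1\circ\dots\circ\psi_n,\qquad H_n=Q_n\circ\Psi_n^{-1}=Q_n\circ\Psi_{n-1}^{-1},\qquad Y_n=\Psi_n(C(I_{n+1})). \]
The sets $Y_n$ decrease. We start with $\Psi_0=\mathrm{id}$, $a_1=e_1$ and $G_1$ close to $|p|-p_1$.

\underline{Step 1} (choice of $\psi_n$ and $I_{n+1}$). Take integral linear coordinates $(s,y)$ on $\T$ with $\partial_s$ a positive multiple of $a_n$. On $C(I_n)$, the momentum $p_s$ is a positive multiple of $Q_n$. Put $r=p_y/p_s$, and let $r_0$ be its value at $p=e_1$. If $h_t(y,r)$ has compact support in the interior of the annulus corresponding to $I_n$, then the flow of $p_sh_t(y,r)$ is homogeneous, preserves $Q_n$, and acts on $(y,r)$ as the Hamiltonian flow of $h_t$. Let $\psi_n$ be its time-one map.

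We choose $h_t$ so that it first moves two points $(y_1,r_0)$ and $(y_2,r_0)$ to different heights and then applies a strong shear. The $y$-displacements of the two points then differ by as much as we like. If $I_{n+1}$ is short enough, the same holds for any two points of $C(I_{n+1})$ over $y_1$ and $y_2$. A loop whose class is not a real multiple of $a_n$ passes over both $y_1$ and $y_2$, and $\Psi_{n-1}$ moves lifted base points by a bounded amount. So we can arrange:
\begin{itemize}
\item[$(*)$] if the class in $\Z^2$ of a loop in $Y_n$ is not a real multiple of $a_n$, then its projection lifts to a path in $\R^2$ of diameter at least $n$.
\end{itemize}

\underline{Step 2} (choice of $Q_{n+1}$). Add to $G_n$ a small convex function $\geq0$ vanishing exactly on $C(I_{n+1})$. Choose $a_{n+1}$ of rational slope, close to $a_n$ and off the $n$-th line in an enumeration of the rational lines. The flow of $H_n$ is periodic on $Y_n$; let $t_n\geq n$ be a period. If each change is small enough compared with all previous choices, then:
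\begin{itemize}
\item $Q_n$ and $H_n$ converge in $C^\infty$ to positive functions $Q=\langle a,p\rangle+G$ and $H$;
\item $a$ has irrational slope;
\item the time-$t_n$ maps of $H$ and $H_n$ differ by at most $1/n$ on $\Sigma:=\{H=1\}$.
\end{itemize}
The hypersurface $\Sigma$ is fibrewise star-shaped. The function $G\geq0$ is convex and vanishes only on the ray through $e_1$. Put $Z=\Sigma\cap\bigcap Y_n$ and $e=a/|a|$.

\underline{Step 3} (the dynamics). Outside $Y_n$ we have $H=Q\circ\Psi_n^{-1}$. So $\Sigma-Z$ is filled by invariant tori with linear flows, whose rotation vectors are $\nabla Q(p)$ with $G(p)>0$. On the invariant set $Z$, the maps $\phi^{t_n}$ converge uniformly to the identity, which forces zero entropy there \cite{glasner}. Hence $\h(\phi^t)=0$.

Suppose that $\nabla Q(p)=\sigma a$ with $\sigma>0$ and $G(p)>0$. Convexity gives $\sigma\langle a,e_1\rangle\leq Q(e_1)=\langle a,e_1\rangle$, so $\sigma\leq1$. But $\sigma\langle a,p\rangle=Q(p)>\max(0,\langle a,p\rangle)$, so $\sigma>1$. This contradiction shows that every invariant set of direction $e$ lies in $Z$.

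A non-zero class in $\Z^2$ is a multiple of $a_n$ for only finitely many $n$. By $(*)$, every loop in $Z$ therefore has contractible projection. If $\TT\subset Z$ is an invariant topological torus, then $\pi|_\TT$ lifts to $\R^2$, and $\Delta_t$ is bounded on $\TT$. So $\TT$ does not have direction $e$.
\end{proof}

\begin{proof}[Proof of theorem III (ii)]
Take a small flow box in $\{|p|=1\}$ in which the Liouville form is $dz+r\,d\theta$. Here $z$ ranges over an interval centered at $0$, and $(\sqrt{2r},\theta)$ are polar coordinates on a transverse disc. With $s=|p|$ and $I=sr$, the symplectic form near the box is $ds\wedge dz+dI\wedge d\theta$.

Fix small $z_0,I_0>0$. Let $w(z,I)$ be a small continuous function which is odd in $z$, supported near the two points $(\pm z_0,I_0)$ and smooth away from them, and which near $(z_0,I_0)$ is the solution of
\[ w\,\big(w^2+(z-z_0)^2\big)=I-I_0 . \]
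Let $\Sigma$ be obtained from $\{s=1\}$ by inserting $\{s=1+w(z,I)\}$. Near the two circles over $(\pm z_0,I_0)$, the equation expresses $I$ as a smooth function of $(z,s)$. So $\Sigma$ is a smooth hypersurface, and we choose $H$ with regular level $\Sigma$.

The function $I$ is constant along orbits in the box. On the two circles $T\Sigma=\ker dI$, so they are closed orbits. Elsewhere the flow is a time change of $\partial_z-\partial_Iw\,\partial_\theta$. Since $w$ is odd in $z$, an orbit entering with $I\neq I_0$ leaves the box at the same point as the flat orbit. An orbit entering with $I=I_0$ converges to the first circle and never leaves.

The two circles are the only recurrent orbits in the box with $I=I_0$. Up to a time change, every other ergodic measure is isomorphic to one of the flat geodesic flow. By Abramov's formula, $\h(\phi^t)=0$.

The first integral $p/|p|$ of the flat flow is a submersion on the entrance disc. So it is not constant on the circle $\{I=I_0\}$ in this disc, and its values there contain an arc. Let $e$ be an irrational direction in this arc, and suppose that a compact invariant set $Z$ has direction $e$. A forward orbit in $Z$ is never trapped, so outside the support of $w$ it follows a straight line of direction $e$. This line is dense in $\T\times\{e\}$. Hence $Z$ contains a point of the entrance circle $\{I=I_0\}$. The forward orbit of this point has bounded displacement, a contradiction.
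\end{proof}

\end{document}
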